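\documentclass[prb,aps]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\n}{{\bf n}}
\newcommand{\w}{{\bf w}}
\newcommand{\cL}{{\cal L}}
\newcommand{\av}{\mathop{\rm av}}

\begin{document}

\title{Complete Screening and a Universal Jump in Disordered Layered Coulomb Gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A stack of lattice Coulomb gases with coupling matrix $J$ and Gaussian random dipoles of covariance $\Delta$ is studied rigorously, at arbitrary temperature and core energy. We construct a renormalized inverse disorder matrix $Q\le J\Delta^{-1}J$ and prove a universal jump: for every integer charge vector $\n$, either $\n\cdot Q\n\ge8$, or $Q\n=0$ and external charges of type $\n$ are completely screened. For one layer this proves complete screening at disorder $\sigma>1/8$. For two layers it proves screening beyond each of the two variational rod lines and excludes one of two competing solutions. For thick stacks it excludes rod phases in a range where they had been predicted. We also prove that beyond the predicted rod unbinding line the gas is not a dilute dielectric, however large the core energy. The method is applied to flux lattices and to the XY model with random phase shifts, which has neither stiffness nor quasi-long-range order once the variance exceeds $\pi/8$.
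\end{abstract}
\maketitle

\section{Introduction}

Quenched disorder can unbind topological defects in two dimensions even at zero temperature. The standard setting is the Coulomb gas with random dipoles, which describes XY models and Josephson arrays with random phase shifts \cite{RSN}. Energy arguments and renormalization group calculations \cite{NSKL,CF,Tang,Scheidl,CLD} place the transition at disorder strength $\sigma=1/8$ in the dilute limit.

Horovitz and Le Doussal (HL) \cite{HL} extended this theory to stacks of layers, as a model for point defects in the flux lattice of a layered superconductor. They used a Cayley tree energy rationale and a Gaussian variational method. For nearest layer coupling $\eta$ they predicted that rods of $N$ aligned charges unbind at
\begin{equation}\label{rod}
\sigma^{(N)}_{cr}=\frac N8\Big[1-2\eta\Big(1-\frac1N\Big)\Big]^2 ,
\end{equation}
and that rod phases decompose into independent charges at stronger disorder. Their two methods disagree on the location of this second transition. For two layers with $1-1/\sqrt2<\eta<1/3$ their variational equations also have two competing solutions.

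These derivations assume a dilute gas, and none controls the phase in which charges have proliferated. Rigorous work has addressed other regimes. In pure systems Debye screening is now known throughout the high temperature phase of the Villain gas \cite{DL}, and universal critical values have been obtained in recent preprints \cite{OAI}. The Kosterlitz-Thouless phase is known to survive dilution \cite{DEG}. With random phases, gauge inequalities \cite{Nish} compare all temperatures with the Nishimori line, where the model is an inference problem \cite{Iba,Abbe,GSp}. A related reconstruction problem for the free field has a proved transition \cite{GSe}, and a modified stiffness jump has been predicted and observed numerically in a disordered loop model \cite{Temkin}. We know of no proof that order is lost at $\sigma>1/8$, even for one layer.

The aim of this paper is to prove such statements for the full interacting layered gas. The idea is to study the information that a periodic function of the disorder can carry about a long wavelength field. We borrow the inference viewpoint from Refs.~\cite{Nish,Iba}, the use of a subadditive block quantity from stochastic homogenization \cite{AKM}, and the fractional moment method from the theory of directed polymers and multiplicative chaos \cite{DS,Kahane}. The new step is to combine them using half-integer charges.

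In section II we define the model and its screening free energy. In section III we show that the polarization cannot be small beyond the line (\ref{rod}). In section IV we prove the main results, the universal jump (\ref{jump}) and complete screening (\ref{screen}). In section V we apply them to one, two and many layers, and in section VI to superconductors. All results concern the disordered side of the transition. We do not prove that an ordered phase exists below the thresholds.

\section{Model for the disordered layered gas}

Charges $n(z)\in\mathbb Z^M$ occupy the sites of an $L\times L$ torus, and each of the $M$ layers is neutral. The product $(\cdot,\cdot)$ sums over layers and over sites or bonds. Let $D=-\nabla\cdot\nabla$ be the lattice Laplacian and $G=2\pi D^{-1}$, so that $G(0)-G(z)=\ln(1+|z|)+O(1)$. The Hamiltonian of HL is
\begin{equation}
H=(n,{\cal J}n)-(V,n),\qquad {\cal J}=JG+E_c ,
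\end{equation}
where $V$ is centered Gaussian with covariance $2\Delta G$. The $M\times M$ matrices $J$ and $\Delta$ are positive definite, $E_c\ge0$ and $T\ge0$. Disorder uncorrelated between layers means $\Delta=\sigma J_0^2$, with $J_0=J_{ll}$, and we write $\eta_l=-J_{l',l'+l}/J_0$, $\eta=\eta_1$.

We use $\E$ for the disorder average, $\|\cdot\|_\nu$ for its $L^\nu$ norms, and $\langle\cdot\rangle$ for thermal averages. Constants $C,c>0$ never depend on $T$, $L$ or the length scales $\ell,r,R$ introduced below. A constant that may depend on $\ell$ is written $C_\ell$.

The potential can be written as $V=2JG\,\nabla\cdot p$, with independent Gaussian dipoles $p_b\in\mathbb R^M$ on the bonds. Their covariance is $(4\pi Q_0)^{-1}$, where
\begin{equation}
Q_0=J\Delta^{-1}J .
\end{equation}
For one layer $Q_0=1/\sigma$. Completing the square gives $H=(n-\rho,{\cal J}(n-\rho))-(\rho,{\cal J}\rho)$, with
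\begin{equation}
\rho={\cal K}^{-1}\nabla\cdot p,\qquad {\cal K}=1+\frac{E_c}{2\pi}J^{-1}D .
\end{equation}
Let $F(p)$ be the free energy and $\Phi(p)=F(p)+(\rho,{\cal J}\rho)$. Then $\Phi$ is even, and
\begin{equation}\label{period}
\Phi(p+u)=\Phi(p)\quad\mbox{if }\ \nabla\cdot u={\cal K}m\ \mbox{ for an integer field } m .
\end{equation}
We call such a field $u$ a period.

A bond field $v$ is called smooth at scale $R$ if it is supported in a square of side $CR$ and obeys $|v|\le C/R$, $|\nabla v|\le C/R^2$. For $u=\w v$ with $\w\in\mathbb R^M$ define
\begin{equation}
{\cal E}(u)=\E\Phi(p+u)-\E\Phi(p).
\end{equation}
Up to $O(R^{-2})$, this is the mean free energy of inserting the external charge $-g=-\nabla\cdot u$, self-energy included. In a dielectric it tends to $(g,J^{ren}Gg)$, which is of order one. Complete screening means ${\cal E}\to0$ as $R\to\infty$.

We need one deterministic bound. With $U=2{\cal J}(\rho-\langle n\rangle)$, Jensen's inequality gives
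\[
\Phi|_{\rho+\rho'}\le\Phi|_\rho+(U,\rho')+(\rho',{\cal J}\rho').
\]
Choosing $\rho'=\pm m$ and using (\ref{period}) yields $|(U,m)|\le(m,{\cal J}m)$. Hence $|U(x)-U(y)|\le C\ln(2+|x-y|)$. In the eigenbasis of $J$, the operator ${\cal K}^{-1}$ is a convolution with a probability distribution, so ${\cal K}^{-1}U$ obeys the same bound. Taking $\rho'=\pm{\cal K}^{-1}g$ we obtain, for $u$ smooth at scale $R\ge2$ and every $p$,
\begin{equation}\label{lip}
|\Phi(p+u)-\Phi(p)|\le C\ln R .
\end{equation}

Shifts of the disorder are described by the Gaussian identity
\begin{equation}
\E\Psi(p+u)=\E[\Psi\cL_u],\qquad \cL_u=e^{S(u)-\frac12\E S(u)^2},\qquad S(u)=4\pi(u,Q_0p).
\end{equation}
We will shift by the fields of charge pairs. Let $\gamma$ be a smooth radial probability density in the unit disc and $\gamma_r(z)=r^{-2}\gamma(z/r)$. The radial continuum field with divergence $\delta_0-\gamma_r$ vanishes for $|z|>r$. Let $e_r$ be its flux through the dual bonds. Then $\nabla\cdot e_r=\delta_0-\gamma_r$ on the lattice, with $\gamma_r$ integrated over unit cells. An {\it open pair} of real charge $\w$, with ends $|x-y|\ge3r$, is
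\begin{equation}\label{open}
u=\w\,[e_r(\cdot-x)-e_r(\cdot-y)] .
\end{equation}
If also $|x-y|\le5r$, let $h$ be the flux of $(y-x)\int_0^1\gamma_r(z-x-\tau(y-x))\,d\tau$. Its divergence is $\gamma_r(\cdot-x)-\gamma_r(\cdot-y)$. A {\it closed pair} of integer charge $\n$ is
\begin{equation}\label{closed}
u=\n\,[e_r(\cdot-x)-e_r(\cdot-y)+h]-\frac{E_c}{2\pi}J^{-1}\n\,\nabla(\delta_x-\delta_y).
\end{equation}
It is a period, with $m=\n(\delta_x-\delta_y)$, and its sum over all bonds is $(y-x)\otimes\n$.

Let $\av$ denote the average over $x$ and $y$, independent and uniform in two squares of side $r/8$ that are at least $3r$ apart. The Appendix shows that for open pairs and large $r$
\begin{equation}\label{mom0}
\w\cdot Q_0\w<2\quad\Longrightarrow\quad\|\av\cL_u\|_{1+\epsilon}\le C
\end{equation}
for some $\epsilon>0$, with $\epsilon$ and $C$ independent of $E_c$. Thus a pair of charge $\w$ at a random position can be hidden in the disorder.

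\section{Energy rationale with screening}

The energy rationale of HL compares the bare energy of a rod with its gain from the bare disorder. Here we include all the other charges. Define their potential, filtered at scale $r$, and its size by
\begin{equation}
\phi_r=2J\,(\gamma_r-\gamma_{2r})*G\langle n\rangle,\qquad
\pi_r=\Big\|\max_{|z|\le r}|\phi_r(z)|\Big\|_\nu .
\end{equation}
By a dilute dielectric we mean a state in which $\pi_r\to0$ as $E_c\to\infty$, uniformly in $r$, for each finite $\nu$. This is the situation in which bare couplings may be used.

Suppose that some integer vector $\n$ satisfies
\begin{equation}\label{HLcrit}
8\,\n\cdot\Delta\n>(\n\cdot J\n)^2 .
\end{equation}
For a rod with nearest layer coupling this reads $\sigma>\sigma_{cr}^{(N)}$. By (\ref{HLcrit}) we can choose $\theta>0$ so that $\w=\theta J^{-1}\Delta\n$ obeys both
\[
\w\cdot Q_0\w=\theta^2\,\n\cdot\Delta\n<2,\qquad \mu\equiv2\n\cdot J\w-\n\cdot J\n>0 .
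\]
Let $R=2^k$ and $L\ge100R$. Take $x,y$ uniform in two squares of side $R$ that are $4R$ apart. For dyadic $r\le R$, let $u^r$ be the open pair (\ref{open}), and let $f_r$ be the mean of $F(p+u^r)-F(p)$ over $p$, $x$ and $y$.

For an upper bound on $f_R$, we use as a trial state the Gibbs state of $p$ with $m=\n(\delta_x-\delta_y)$ added. Since $\E V=0$ and $\E\langle n\rangle=0$,
\begin{equation}\label{up}
f_R\le\max_{x,y}\big[(m,{\cal J}m)-2(m,JG\nabla\cdot u^R)\big]\le-2\mu\ln R+C .
\end{equation}

For a lower bound, we enlarge the pair one scale at a time. Concavity of $F$ gives
\[
F(p+u^{2r})-F(p+u^r)\ge-\w\cdot[\phi_r(x)-\phi_r(y)]\big|_{p+u^{2r}} .
\]
Divide the two large squares into squares of side $r/4$. On each pair of small squares, bound $|\phi_r|$ by its maximum and apply H\"older's inequality and (\ref{mom0}), with $\nu=1+1/\epsilon$. For $r\ge r_0$ this gives $f_{2r}-f_r\ge-C\pi_r$, with $C$ independent of $E_c$. The starting value $f_{r_0}$ is bounded, by the argument that led to (\ref{lip}).

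Summing over scales and comparing with (\ref{up}), we conclude that (\ref{HLcrit}) implies
\begin{equation}\label{polar}
\frac1k\sum_{j<k}\pi_{2^j}\ge c-\frac{C}{k},\qquad c>0\ \mbox{ independent of $T$ and }E_c .
\end{equation}
No core energy therefore makes the gas a dilute dielectric beyond the line (\ref{rod}), for any $N$. The same holds for arbitrary charge vectors and arbitrary $J$ and $\Delta$.

\section{Information method}

\subsection{The renormalized inverse disorder}

For a finite set $B$ of bonds of the plane, let $\Gamma_B$ be the group of periods supported in $B$, with $m$ finitely supported. Let $\Pi_B$ be the conditional expectation given the $\Gamma_B$-invariant events of $p|_B$. It has three properties.

(i) Let the sets $B_i$ be disjoint, let $X_i$ depend only on $p|_{B_i}$, and let $\Psi$ be invariant under each $\Gamma_{B_i}$. Integrating over one set at a time gives $\E[\Psi\prod_i X_i]=\E[\Psi\prod_i\Pi_{B_i}X_i]$.

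(ii) If $B$ is the disjoint union of the $B_i$, then $\Gamma_{B_i}\subset\Gamma_B$. Hence $\Pi_B=\Pi_B\prod_i\Pi_{B_i}$.

(iii) If $u,u'$ are supported in $B$ and $u-u'\in\Gamma_B$, then $\Pi_B\cL_u=\Pi_B\cL_{u'}$.

A block $B_\ell$ consists of the bonds that leave an $\ell\times\ell$ square of sites to the right or upward. We tile the plane by such blocks, and a hat denotes the application of $\Pi_B$ in every block. For a constant field $a\in\mathbb R^2\otimes\mathbb R^M$, restricted to the block, define the symmetric matrix $Q_\ell$ by
\begin{equation}
\|\Pi_{B_\ell}S(a)\|_2^2=4\pi\ell^2\,a\cdot Q_\ell a .
\end{equation}
This is the Fisher information on $a$ that remains when $p$ is known only up to periods. Clearly $0\le Q_\ell\le1\otimes Q_0$.

By (ii) and independence, $\|\Pi_BS(a)\|_2^2$ is subadditive in $B$. Therefore
\begin{equation}\label{sub}
Q_R\le Q_\ell+C\ell/R ,
\end{equation}
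and $Q_\ell$ converges as $\ell\to\infty$. If $\ell$ divides $R$ and $a$ is restricted to $B_R$, orthogonality gives the exact loss of information
\begin{equation}\label{loss}
\|\hat S(a)-\Pi_{B_R}S(a)\|_2^2=4\pi R^2\,a\cdot(Q_\ell-Q_R)a .
\end{equation}
A rotated or reflected copy of $B_R$ is also tiled by blocks $B_\ell$, up to $O(\ell R)$ bonds. The limit is therefore invariant under the symmetries of the square, and
\begin{equation}\label{Qdef}
\lim_{\ell\to\infty}Q_\ell=1\otimes Q,\qquad 0\le Q\le Q_0 .
\end{equation}
The $M\times M$ matrix $Q$ does not depend on temperature. We also write
\[
q_\ell(\w)=\max_{|\hat e|=1}(\hat e\otimes\w)\cdot Q_\ell(\hat e\otimes\w),
\]
which tends to $\w\cdot Q\w$.

\subsection{The universal jump}

The shifts by one half of a closed pair and by minus one half of it differ by a period. If both can be hidden in the disorder, a large block cannot distinguish them, whereas its small blocks can. Information is then lost at every scale, which is incompatible with a nonzero limit. We now make this precise.

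Suppose that $\n\cdot Q\n<8$ for an integer vector $\n$. Then $q_\ell(\n/2)\le q<2$ for a fixed $q$ and all large $\ell$. Let $r$ be a multiple of $8\ell$ and $R=10r$. Consider closed pairs $u$ of charge $\n$ supported in $B_R$, with their two squares displaced by $4r\hat e$ along a lattice axis. Set $Z_\pm=\av\hat\cL_{\pm u/2}$. Properties (ii) and (iii) give
\begin{equation}\label{equal}
\Pi_{B_R}Z_+=\Pi_{B_R}Z_- .
\end{equation}
The Appendix proves the renormalized form of (\ref{mom0}),
\begin{equation}\label{mom}
\|Z_\pm\|_{1+\epsilon}\le C\qquad\mbox{for } r\ge r_0(\ell),
\end{equation}
with $\epsilon\le1$ and $C$ independent of $\ell$.

Fix a constant field $a$ on $B_R$ and let $Y=[\hat S(a)-\Pi_{B_R}S(a)]/R$. By (\ref{equal}), the second term of $Y$ does not contribute to $\E[Y(Z_+-Z_-)]$. The first term is a sum over independent small blocks.

By (\ref{blk}), a block at distance $d\ge C\ell$ from the pair contributes $4\pi\ell^2a\cdot Q_\ell\bar u_B+O(\ell^3/d^2)$ to $\E[\hat S(a)(\hat\cL_{u/2}-\hat\cL_{-u/2})]$. Here $\bar u_B$ is the mean of $u$ on the block. The $O(1)$ closer blocks contribute at most $C_\ell$. Since $\sum_B\ell^2\bar u_B=(y-x)\otimes\n$, we obtain
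\begin{equation}\label{corr}
\E[Y(Z_+-Z_-)]=\frac{8\pi}{5}\,a\cdot Q_\ell(\hat e\otimes\n)+O\Big(C_\ell\frac{\ln r}{r}\Big).
\end{equation}

On the other hand, $Y$ is a difference of two conditional expectations of the Gaussian variable $S(a)/R$, so all its moments are bounded. With $\nu=1+1/\epsilon$, the Cauchy-Schwarz inequality gives $\|Y\|_\nu^\nu\le\|Y\|_2\|Y\|_{2\nu-2}^{\nu-1}\le C\|Y\|_2$. We apply H\"older's inequality to (\ref{corr}), use (\ref{loss}) and (\ref{mom}), and let $r\to\infty$:
\[
|a\cdot Q_\ell(\hat e\otimes\n)|\le C\,[a\cdot(Q_\ell-1\otimes Q)a]^{1/(2\nu)} .
\]
The right side vanishes as $\ell\to\infty$, and $a$ is arbitrary. We have proved that for every $\n\in\mathbb Z^M$
\begin{equation}\label{jump}
\mbox{either}\quad\n\cdot Q\n\ge8\qquad\mbox{or}\qquad Q\n=0 .
\end{equation}
This is a counterpart, for quenched disorder, of the Nelson-Kosterlitz jump \cite{NK}.

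\subsection{Complete screening}

Because of the logarithm in (\ref{lip}), we need a rate for the decay of $q_\ell=q_\ell(\n)$ when $Q\n=0$. Let $u_z$ be the translates of one closed pair of charge $\n$ with $y-x=4r\hat e$. Their sum over all $z\in\mathbb Z^2$ is the constant field $4ra$, where $a=\hat e\otimes\n$.

Take $R=r^2$, with $r$ a multiple of $\ell$, and keep only the translates supported in $B_R$. On $B_R$ the field $a-\sum_zu_z/4r$ is bounded, and it vanishes farther than $Cr$ from the boundary. Put
\[
N_z=\hat\cL_{u_z}-1-\hat S(u_z).
\]
By (iii), $\Pi_{B_R}\cL_{u_z}=1$, and so $\Pi_{B_R}S(u_z)=-\Pi_{B_R}N_z$. Hence
\[
a\cdot Q_Ra\le\frac{C}{r^2}\max_z\sum_{z'}|\E N_zN_{z'}|+\frac{Cr}{R}.
\]
The variable $N_z$ has no term linear in the field. Accordingly, the Appendix bounds the first term on the right by $C(q_\ell^2+\ell^Cr^{-1/3})$ once $q_\ell$ is small.

We choose $r=\ell^\kappa$ with a large fixed integer $\kappa$, and use both axes $\hat e$. This gives
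\begin{equation}
q_{\ell^{2\kappa}}\le Cq_\ell^2+C/\ell .
\end{equation}
Along the sequence $\ell_{j+1}=\ell_j^{2\kappa}$, the numbers $y_j=q_{\ell_j}+\ell_j^{-1/2}$ obey $y_{j+1}\le Cy_j^2$. For large $\ell_0$ it follows that $Cy_j\le\exp(-2^j)$. Equation (\ref{sub}) extends the estimate to all $\ell$:
\begin{equation}\label{rate}
q_\ell\le C\exp[-c(\ln\ell)^\alpha],\qquad\alpha=\ln2/\ln(2\kappa).
\end{equation}

Let ${\cal N}$ be the real span of the integer vectors with $\n\cdot Q\n<8$. Since $\sqrt{q_\ell}$ is a seminorm, (\ref{rate}) holds for every $\w\in{\cal N}$. Let $u=\w v$ with $v$ smooth at scale $R$, and take $\ell=\lfloor\sqrt R\rfloor$. The estimates (\ref{blk}) hold with $d=R$ on each of $O(R^2/\ell^2)$ blocks, so
\begin{equation}\label{chi}
\|\hat\cL_u-1\|_2^2\le C\,[q_\ell(\w)+\ell^2/R^2].
\end{equation}

The function $\Psi(p)=\Phi(p+u)-\Phi(p)$ is invariant under all periods. Since $\Phi$ is even, $\E\Psi(p-u)=-{\cal E}(u)$. Property (i) then gives $2{\cal E}(u)=\E[\Psi(1-\hat\cL_{-u})]$. Combining (\ref{lip}), (\ref{rate}) and (\ref{chi}), we conclude that
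\begin{equation}\label{screen}
|{\cal E}(\w v)|\le C\exp[-c(\ln R)^\alpha]\qquad\mbox{for all }\w\in{\cal N}.
\end{equation}
This holds for every $E_c\ge0$, uniformly in $T\ge0$ and $L\ge CR$.

\section{Phase diagram}

\subsection{General case and the single layer}

We know that $Q$ vanishes on ${\cal N}$ and that $Q\le Q_0$. The jump (\ref{jump}) therefore gives a rule which involves only bare parameters and can be iterated:
\begin{equation}\label{rule}
(\n-\w)\cdot Q_0(\n-\w)<8\ \mbox{ for some }\w\in{\cal N}\quad\Longrightarrow\quad\n\in{\cal N}.
\end{equation}
One starts from $\w=0$. For a single layer, complete screening follows for all $\sigma>1/8$.

The Cauchy-Schwarz inequality gives $\n\cdot Q_0\n\ge(\n\cdot J\n)^2/\n\cdot\Delta\n$, with equality when $J\n$ is parallel to $\Delta\n$. In that case complete screening holds everywhere beyond the line (\ref{HLcrit}) of HL. This includes every $\n$ when $\Delta\propto J$. In the rest of this section $\Delta=\sigma J_0^2$, so that $\n\cdot Q_0\n=|J\n|^2/\sigma J_0^2$.

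\subsection{Two layers}

The rod $\n=(1,1)$ has $\n\cdot Q_0\n=2(1-\eta)^2/\sigma$. Once it lies in ${\cal N}$, we apply (\ref{rule}) to $\n=(1,0)$ with $\w=(\frac12,\frac12)$, which gives the value $(1+\eta)^2/2\sigma$. Thus, for $0\le\eta<1$,
\begin{align}
&\mbox{rods are completely screened for }\ \sigma>(1-\eta)^2/4,\\
&\mbox{all charges are completely screened for }\ \sigma>\max\{(1-\eta)^2/4,\ (1+\eta)^2/16\}.
\end{align}
These are the two variational lines of HL, now established as rigorous bounds. Their energy rationale placed the second transition at
\begin{equation}\label{second}
\sigma=\eta^2/[4(\sqrt2-1)^2].
\end{equation}
This is larger than our bound for all $\eta>1-1/\sqrt2$, so it is excluded.

For $\eta\le1/3$ the maximum above equals $(1-\eta)^2/4$, and both modes are screened as soon as $\sigma$ exceeds this value. The pure rod solution of HL, in which one mode stays unscreened, therefore does not occur in the window $1-1/\sqrt2<\eta<1/3$.

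Finally, (\ref{rule}) with $\w=0$ shows that all charges are screened for $\sigma>(1+\eta^2)/8$. This is the better bound at weak coupling.

\subsection{Many layers}

Consider a periodic stack of $M\ge4$ layers with nearest layer coupling $0\le\eta<1/2$. A single charge has $|J\n|^2/J_0^2=1+2\eta^2$, and a rod with $N=2$ has $2\eta^2+2(1-\eta)^2$.

Suppose the latter value is below $8\sigma$, which forces $\sigma>1/8$. For odd $M$ the $N=2$ rods span $\mathbb R^M$. For even $M$ they span the orthogonal complement of the alternating vector. Rule (\ref{rule}) then assigns to a single charge the value $(1+2\eta)^2/M\sigma<1/\sigma<8$. Hence all charges are completely screened for
\begin{equation}\label{star}
\sigma>\sigma_*=\tfrac18\big[2\eta^2+\min\{1,\,2(1-\eta)^2\}\big].
\end{equation}
The line (\ref{second}) lies above $\sigma_*$ for $\eta\ge0.32$, and no rod phase exists between the two. At $\eta=0.45$, for example, rods were predicted to persist up to $\sigma=0.295$, whereas $\sigma_*=0.126$.

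The mechanism is general. In any translation invariant periodic stack, suppose ${\cal N}$ contains a nonzero vector supported on $N$ consecutive layers. Its translates span a space of codimension at most $N-1$, so $Q$ has rank at most $N-1$. Then $Q_{ll}={\rm Tr}\,Q/M\le(N-1)\|Q_0\|/M$. By (\ref{jump}), $Q=0$ once $M>(N-1)\|Q_0\|/8$. In a thick stack, the collapse of $Q$ for one rod thus forces its collapse for every charge.

\section{Application to superconductors}

\subsection{Arrays with random phase shifts}

Consider the XY model $H=-J_{XY}\sum\cos(\theta_i-\theta_j-A_{ij})$ at $T>0$, with independent Gaussian $A_{ij}$ of variance $\pi\sigma$. Write $A_{ij}=2\pi p_b$, where $b$ is the dual bond, and take $M=1$, $E_c=0$. An element of $\Gamma_B$ is then an integer field plus a gauge transformation supported in the block $B$. The free energy is invariant under both, so section IV applies. We assume $\sigma>1/8$.

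Add a twist $\vartheta/L$ on all horizontal bonds. The free energy is $2\pi$-periodic in $\vartheta$ and obeys $F''\le J_{XY}$, so $|F'|\le\pi J_{XY}$. Gaussian integration by parts gives the helicity modulus as $\Upsilon_L=\E F''=\E[F'S(u)]$, where $u$ is the constant field of a unit twist. By (i), we may project $S(u)$ on blocks of side $\lfloor\sqrt L\rfloor$, leaving $O(L^{3/2})$ bonds unprojected. Then (\ref{rate}) gives
\begin{equation}
|\Upsilon_L|\le CJ_{XY}\exp[-c(\ln L)^\alpha].
\end{equation}

For the correlation $\Psi=\langle\cos(\theta_0-\theta_x)\rangle$ we rotate spins on nested annuli, in the spirit of Ref.~\cite{MS}. Let $u_j$ be the gauge transformation that rotates by $\pi$ inside radius $4^j$ and interpolates smoothly to zero at radius $2\cdot4^j<|x|/4$. It is smooth at scale $4^j$ and changes the sign of $\Psi$. Therefore
\[
\E\Psi=\E\Big[\Psi\prod_j\tfrac12(1-\cL_{u_j})\Big].
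\]
For $j\ge j_0$, the blocks of side $2^j$ that cover different annuli are disjoint and avoid $0$ and $x$. By (i) and (\ref{chi}), each annulus contributes a factor at most $Ce^{-cj^\alpha}$. For $L\ge C|x|$ we obtain
\begin{equation}
|\E\langle\cos(\theta_0-\theta_x)\rangle|\le C\exp[-c(\ln|x|)^{1+\alpha}].
\end{equation}
This decays faster than any power. Both bounds are uniform in temperature, so neither stiffness nor quasi-long-range order survives when the variance exceeds $\pi/8$.

\subsection{Flux lattices}

HL map the vacancies and interstitials of a flux lattice without Josephson coupling onto the layered gas, and we take that mapping as given. The disorder is nearly uncorrelated between layers. The couplings obey $\sum_{l\ne0}\eta_l=1$, and their range $l_0$ is of the order of the flux line spacing divided by the layer spacing.

For a finite open stack with all $\eta_l>0$, the matrix $J$ is positive definite. Rule (\ref{rule}) then gives complete screening in every layer for $\sigma>\frac18(1+\sum_{l\ne0}\eta_l^2)$. For the exponential couplings $\eta_l\propto e^{-|l|/l_0}$ considered by HL, this reads
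\begin{equation}
\sigma>\frac18\Big[1+\frac12\tanh\frac1{2l_0}\Big].
\end{equation}
For their range $l_0\approx10$--$100$, the bound is within $2.5\%$ of the predicted value $1/8$. It holds for any number of layers and any defect core energy.

\section{Discussion}

We have shown that the disorder induced loss of stiffness follows from the periodicity of the free energy and the Gaussian law of the dipoles, with no assumption of diluteness. The thresholds coincide with the predicted ones for a single layer, for the two rod lines of a bilayer, and whenever $\Delta\propto J$. The jump (\ref{jump}) and the rule (\ref{rule}) apply to arbitrary stacks, and they remove part of the predicted rod phases.

Three questions remain open. First, we have not proved order below the thresholds, so their sharpness still rests on the heuristic arguments of Refs.~\cite{NSKL,CF,Tang,Scheidl,CLD,HL}. Second, in a many layer stack with $\min_N\sigma_{cr}^{(N)}<\sigma\le\sigma_*$, we have in general proved only the polarization bound (\ref{polar}), and not screening of all charges. Third, our bounds do not depend on $T$. They do not give the thermal branch of the phase boundary, and the rate (\ref{screen}) is presumably far from optimal.

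\appendix
\section{Evaluation of some moments}

Let $u$ be an open pair of charge $\w$, or a real multiple of a closed pair with resulting charge $\w$. Let $d$ be one plus the distance to the nearer end. By (\ref{open}) and (\ref{closed}), $u$ vanishes for $d>Cr$, and $|u|\le C/d$, $|\nabla u|\le C/d^2$. Except on the bonds touching $x$ and $y$, it equals $\w$ times a bond field of magnitude at most $1/(2\pi d)+O(1/r+1/d^2)$.

Everything below also holds with $\Pi_B$ replaced by the identity and $Q_\ell$ by $1\otimes Q_0$. That version, with $\ell=2$, gives (\ref{mom0}).

\subsection{Single blocks}

For a block $B$ of side $\ell\ge2$, define
\[
\xi_B=\Pi_B\cL_{u|_B}-1,\qquad s_B=\Pi_BS(u|_B),\qquad\bar s_B=\Pi_BS(\bar u_B),\qquad\delta_B=\|S(u|_B)\|_2 .
\]
Then $\hat\cL_u=\prod_B(1+\xi_B)$, with independent factors of mean one. Conditional expectation contracts all norms, so $\|\xi_B\|_2^2\le e^{\delta_B^2}-1$. For $\delta_B\le1$ we likewise have $\|\xi_B\|_3\le C\delta_B$ and $\|\xi_B-s_B\|_2^2\le e^{\delta_B^2}-1-\delta_B^2\le\delta_B^4$.

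Call $B$ a core block if it lies within $C_0\ell$ of an end, and an ordinary block otherwise. Here $C_0$ is chosen so that $\delta_B\le C\ell/d\le1$ on ordinary blocks. On these,
\begin{equation}\label{blk}
\|\xi_B\|_3\le\frac{C\ell}{d},\qquad
\|\xi_B-s_B\|_2+\|s_B-\bar s_B\|_2\le\frac{C\ell^2}{d^2},\qquad
\|\bar s_B\|_2^2=4\pi\ell^2\bar u_B\cdot Q_\ell\bar u_B .
\end{equation}
There are $O(1)$ core blocks. On them $\delta_B^2\le C\ln\ell$, so $\|\xi_B\|_2$ and $\|s_B\|_2$ are at most $\ell^C$.

For $\xi\ge-1$ and $0<\epsilon\le1$, Taylor expansion gives
\[
(1+\xi)^{1+\epsilon}\le1+(1+\epsilon)\xi+\tfrac12\epsilon(1+\epsilon)\xi^2+|\xi|^3 .
\]
Let $q\ge q_\ell(\w)$. By (\ref{blk}), an ordinary block satisfies
\[
\ln\E(1+\xi_B)^{1+\epsilon}\le\epsilon(1+\epsilon)\frac{q\,\ell^2}{2\pi d^2}+C\Big(\frac{\ell^3}{d^3}+\frac{\ell^2}{rd}\Big).
\]
The error terms sum to $O(1)$, uniformly in $\ell$. Let $O$ be a set of ordinary blocks at distance at least $t_1$ from $x$ and $t_2$ from $y$, with $1\le t_i\le r$. Then
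\begin{equation}\label{outer}
\E\prod_{B\in O}(1+\xi_B)^{1+\epsilon}\le C\Big(\frac{r^2}{t_1t_2}\Big)^{\epsilon(1+\epsilon)q}.
\end{equation}
Including the core blocks costs a further factor $\ell^C$.

\subsection{The fractional moment}

Let $q<2$, and choose $\epsilon\le1$ with $\lambda\equiv\epsilon[2-(1+\epsilon)q]>0$. For $Z=\av\hat\cL_u$ we have $\E Z^{1+\epsilon}=\av\E[\hat\cL_uZ^\epsilon]$.

Fix $u$, with ends $x,y$, and write $Z=\sum_{t_1,t_2}Z_{t_1t_2}$ with dyadic $t_i\ge1$. The term $Z_{t_1t_2}$ collects the pairs $u'$ with $t_1/2<|x'-x|\le t_1$ and $t_2/2<|y'-y|\le t_2$, where $t_i=1$ includes distance zero. These pairs have total weight at most $C(t_1t_2/r^2)^2$. Moreover, $Z^\epsilon\le\sum Z_{t_1t_2}^\epsilon$.

Call a block inner if it lies within $2t_1$ of $x$ or within $2t_2$ of $y$, and outer otherwise. On the inner blocks,
\[
\E[\hat\cL_u^{in}\hat\cL_{u'}^{in}]\le\exp\sum_B\|\xi_B\|_2\|\xi_B'\|_2\le\Lambda\equiv\exp(C+C_\ell/t_1+C_\ell/t_2).
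\]
Indeed, blocks that are ordinary for both pairs contribute at most $C\int d^2z/(dd')=O(1)$. A core block near $x$ or $x'$ contributes at most $C_\ell/t_1$, and similarly near $y$ or $y'$.

We apply Jensen's inequality to the inner variables, under the probability weight $\hat\cL_u^{in}$. We then apply the inequalities of H\"older and Minkowski to the outer variables:
\[
\E[\hat\cL_uZ_{t_1t_2}^\epsilon]\le\|\hat\cL_u^{out}\|_{1+\epsilon}
\Big[C\Big(\frac{t_1t_2}{r^2}\Big)^2\Lambda\max_{u'}\|\hat\cL_{u'}^{out}\|_{1+\epsilon}\Big]^\epsilon .
\]
Outer blocks are at distance at least $t_1$ from both $x$ and $x'$, and at least $t_2$ from both $y$ and $y'$. Hence (\ref{outer}) applies to both norms. An outer block can be a core block only if some $t_i\le C\ell$, and its cost is then absorbed in $\Lambda$. Therefore
\[
\E Z^{1+\epsilon}\le C\Big[\sum_{t\le r}(t/r)^\lambda e^{C_\ell/t}\Big]^2 ,
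\]
where $t$ runs over dyadic values. As $r\to\infty$, the bracket becomes bounded independently of $\ell$. This proves (\ref{mom}).

\subsection{Overlap of two periods}

Let $u=u_z$, $u'=u_{z'}$, $N=N_z$, $N'=N_{z'}$ and $q=q_\ell(\n)$, as in section IV C. Put $\varepsilon=\ell^Cr^{-1/3}$, which is small for large $\kappa$. The variables $N,N'$ are centered, and they are independent unless $|z-z'|\le Cr$. Let $t$ be the least distance between an end of $u$ and an end of $u'$. For $\tau\ge1$, at most $C\tau^2$ values of $z'$ have $t\le\tau$.

For $t\le\sqrt r$ we use (\ref{outer}) with $\epsilon=1$ and $q\le1/8$. It gives $|\E NN'|\le\ell^Cr^{1/2}$. These terms contribute at most $\ell^Cr^{-1/2}$ to $r^{-2}\sum_{z'}|\E NN'|$.

For $t>\sqrt r$, no block is a core block for both pairs, and $|\E\xi_B\xi_B'|\le\ell^C/t$ for every block. We also have
\[
\int\frac{d^2z}{dd'}\le C\ln\frac{Cr}{t},\qquad
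\int d^2z\Big(\frac1{d^2d'}+\frac1{dd'^2}\Big)\le\frac{C\ln r}{t}.
\]
Set $\beta=\sum_B\E\xi_B\xi'_B$. Equation (\ref{blk}) gives
\[
\sum_B|\E\xi_B\xi'_B|\le Cq\ln(Cr/t)+\varepsilon .
\]
It also shows that $\sum_B\E\xi_Bs'_B$, $\sum_B\E s_B\xi'_B$ and $\sum_B\E s_Bs'_B$ all equal $\beta+O(\varepsilon)$. Finally, $\E\hat\cL_u\hat\cL_{u'}=\prod_B(1+\E\xi_B\xi'_B)=e^{\beta+O(\varepsilon)}$. Hence
\[
|\E NN'|\le|e^{\beta+O(\varepsilon)}-1-\beta|+C\varepsilon
\le C\Big[q^2\ln^2\frac{Cr}{t}+\varepsilon\Big]\Big(\frac{Cr}{t}\Big)^{Cq}.
\]
When $Cq\le1$, the singularity at small $t$ is integrable in two dimensions. We obtain $r^{-2}\sum_{z'}|\E NN'|\le C(q^2+\varepsilon)$, as used in section IV C.

\end{document}
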